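# Almost all hyperelliptic zeta functions over a fixed finite field have only simple zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any finite field of odd order. We prove that, as the genus tends to infinity, 100% of hyperelliptic curves have a zeta function all of whose zeros are simple. We also prove that 100% of these zeta functions are nonzero at any prescribed point. This settles the statistical non-vanishing conjecture for quadratic $L$-functions over $\mathbb F_q(X)$, for every odd $q$ and every point of the critical line. The proof shows that a summand of Frobenius is 2-adically equidistributed, apart from one coordinate.

## 1. Introduction

Let $q$ be an odd prime power. Let $\mathcal H_d$ be the set of monic squarefree $F\in\mathbb F_q[X]$ of degree $d\ge3$, with the uniform measure. The smooth projective curve $C_F:Y^2=F(X)$ has genus $g=\lfloor (d-1)/2\rfloor$ and Jacobian $J_F$. Write
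$$\#C_F(\mathbb F_{q^m})=q^m+1-\sum_{i=1}^{2g}\alpha_i^m,\qquad L_F(\xi)=\prod_{i=1}^{2g}(1-\alpha_i\xi).$$

Kurlberg and Rudnick [KR] found the distribution of $\#C_F(\mathbb F_q)$ for $q$ fixed and $g\to\infty$. Behind their work is the question of Katz and Sarnak [KS]: in this limit, do the zeros of $L_F$ behave like the eigenvalues of a random matrix in $USp(2g)$? That model predicts that zeros almost never coincide and almost never lie at a prescribed point. We prove both predictions. All implied constants in this paper are absolute.

**Theorem A.** For every odd $q$ and every $d\geq 3$,
$$\Pr_{F\in\mathcal H_d}\big(L_F\text{ has a multiple zero}\big)\ll \exp\big(-\tfrac1{50}\sqrt{\log d}\big).$$

**Theorem B.** For every odd $q$, every $d\ge3$ and every $\xi\in\mathbb C$,
$$\Pr_{F\in\mathcal H_d}\big(L_F(\xi)=0\big)\ll \exp\big(-\tfrac1{50}\sqrt{\log d}\big).$$

Multiplying $F$ by a constant replaces $\xi$ by $\pm\xi$, so both theorems extend to non-monic $F$. Theorem B therefore proves in full the folklore conjecture stated as Conjecture 1 in [KPS]: for each odd $q$ and each $s$ on the critical line, $L(s,\chi_D)\neq0$ for 100% of squarefree $D$. Exceptions to both theorems occur infinitely often [Li].

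**Corollary.** Fix $q$, an integer $h$, and an abelian variety $A/\mathbb F_q$. With probability tending to 1 as $d\to\infty$:

1. $\operatorname{End}_{\mathbb F_q}(J_F)$ is commutative, and $J_F$ has no nonzero $\mathbb F_q$-isogeny factor of dimension at most $h$.
2. The quadratic twist of $A$ by $F$ has rank 0 over $\mathbb F_q(X)$.
3. The point counts have exactly the mean square predicted by random matrix theory:
$$\lim_{N\to\infty}\frac1N\sum_{m\le N}q^{-m}\big(\#C_F(\mathbb F_{q^m})-q^m-1\big)^2=2g.$$

Parts 1 and 2 follow from Tate's theorem [Ta] and the finiteness of the set of isogeny classes of bounded dimension. The limit in part 3 is the sum of the squared multiplicities of the zeros.

### Previous results

- For $g$ fixed and $q\to\infty$, stronger statements are due to Chavdarov [Ch] and Kowalski [Ko].
- For $q$ fixed and $d$ odd, Bui and Florea [BF] showed that on average at least 67.25% of the zeros are simple. They also showed that at least 94.27% of the central values are nonzero.
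- Ellenberg, Li and Shusterman [ELS] bounded the limiting proportion vanishing at a given point by $O(q^{-1/276})$, as $q$ runs through powers of a prime. They also proved simplicity of all zeros for certain factorization types, which have density zero.
- Homological stability gives zero statistics for Fourier supports bounded in terms of $q$; see Wang [Wa].
- Koymans, Pagano and Shusterman [KPS] proved 100% non-vanishing at the central point when $q\equiv1\pmod 8$ and $d$ is odd. In that case their bound $O(d^{-c})$ is better than ours.

I know of no earlier result, for any fixed $q$, giving even a positive proportion of curves with only simple zeros.

### Method and credit

Reduction modulo 2, as in [ELS], confines multiple zeros to small summands of the 2-adic Tate module. Over a suitable infinite constant extension, Frobenius on such a summand comes from a pro-2 string link with few strands. We prove that its law is almost invariant under Brunnian braids, those which become trivial when any one of certain strands is deleted. This gives equidistribution except in one coordinate, which is enough for both theorems.

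Varying several primes over a cube and applying Chebotarev's theorem is Smith's idea [Sm]. Repeated Cauchy–Schwarz is used for that purpose in [KPS], where it is credited to Koymans and Smith. The dictionary between primes and links is described in [Mo]. We reprove the forms we need of Milnor's cyclic symmetry and of the unitarity of the Gassner representation (compare [KLW]). Lemma 7.1 is a version of Oesterlé's bound [Oe].

## 2. Reduction to a small summand

We may assume that $d$ exceeds an absolute constant. Put
$$k=\lfloor\tfrac12\sqrt{\log d}\rfloor,\qquad M=2^{k/14},\qquad \eta=\exp(-d^{1/4}).$$
Let $d_1,d_2,\dots$ be the degrees of the prime factors of $F$.

**Lemma 2.1.** For each $e\geq 1$, the probability that $e$ divides some $d_i$ is $O(\log d/e)$. Outside an event of probability $O((\log d)^2/M)$:

1. $\gcd(d_i,d_j)\le M$ for $i\ne j$;
2. $\sum_i2^{v_2(d_i)}\le M$;
3. for every odd $e\le M$, at least $k$ of the $d_i$ are at least $\sqrt d$ and prime to $2e$.

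*Proof.* There are at most $q^m/m$ primes of degree $m$, and $|\mathcal H_d|\ge\frac23q^d$. So the expected number of prime factors of degree $m$ is $O(1/m)$, and the expected number of pairs of degrees $m,m'$ is $O(1/mm')$. Markov's inequality gives the first assertion, (1) and (2).

For (3), let $S$ be the set of $m\in[\sqrt d,d]$ prime to $2e$. Then $\sum_{m\in S}1/m\gg\log d/\log\log d$. Let $f$ be multiplicative and supported on squarefree polynomials, with $f(P)=1/2$ if $\deg P\in S$ and $f(P)=1$ otherwise. Since $d=\sum_{P\mid F}\deg P$,
$$d\sum_{F\in\mathcal H_d}f(F)\le q^d\sum_{\deg G<d}\frac{f(G)}{q^{\deg G}}\ll d\,q^d\exp\Big(-\frac12\sum_{m\in S}\frac1m\Big).$$
Hence (3) fails with probability $O(M2^k\exp(-c\log d/\log\log d))$ for some $c>0$. ∎

Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_2$. The zeros of $L_F$ are 2-adic units. For odd $e$, say that a unit has *type $e$* if its reduction is an $e$-th root of unity. Put
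$$n=\sum_i\gcd(d_i,e)\,2^{v_2(d_i)},$$
so that $n\equiv d\pmod 2$.

The Frobenius module $J_F[2]$ is a subquotient of the permutation module $\bigoplus_i\mathbb F_2[Z]/(Z^{d_i}-1)$ on the roots of $F$. It is obtained by removing one trivial composition factor if $d$ is odd, and two if $d$ is even. Thus $L_F$ has $n-1$ or $n-2$ zeros of type $e$, according as $n$ is odd or even.

**Proposition 2.2.** Fix an odd $e$ and a monic squarefree $F_0$. Fix $k$ distinct integers $d_t\ge\sqrt d$, indexed by $t\in T$. Assume they are prime to $2e$, that none is the degree of a prime factor of $F_0$, and that $\deg F_0+\sum d_t=d$. Let $F=F_0\prod_{t\in T}P_t$, where the $P_t$ are independent uniform monic primes of degree $d_t$. Suppose $n\le M^2$. Then each of the following events has probability $O(M^{12}2^{-k})$:

(a) $L_F$ has a multiple zero of type $e$;

(b) $L_F(\xi)=0$, for a given $\xi$ of type $e$.

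*Deduction of Theorems A and B.* Frobenius is semisimple on the rational Tate module [Ta]. So a multiple zero gives an eigenspace of dimension at least 2, and hence one in $J_F[2]\otimes\overline{\mathbb F}_2$. If the reduced eigenvalue has order $e>1$, then $e$ must divide two of the $d_i$. Under (1), every multiple zero therefore has type $e$ for some odd $e\le M$.

Condition on a list of degrees satisfying (1)–(3). Given an odd $e\le M$, we have $n\le M^2$. Choose $k$ degrees as in (3); each occurs only once, by (1). Condition on the other prime factors and apply (a). Summing over $e$ gives $O(M^{13}2^{-k})=O(1/M)$, which proves Theorem A.

For Theorem B we may assume that $\xi$ is algebraic and a 2-adic unit. Let $e$ be the order of its reduction. If $e\le M$, use (b) in the same way. Otherwise $L_F(\xi)=0$ forces $e$ to divide some $d_i$, and Lemma 2.1 applies. ∎

The rest of the paper proves Proposition 2.2.

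## 3. String links and their symplectic action

### 3.1. String links

Let $\Gamma$ be the free pro-2 group on $x_1,\dots,x_n$, and put $z=x_1\cdots x_n$. We use two standard facts: the centralizer of $x_a$ is $x_a^{\mathbb Z_2}$, and $x_a\mapsto1+\mathsf x_a$ embeds $\Gamma$ in $\mathbb Z_2\langle\langle\mathsf x_1,\dots,\mathsf x_n\rangle\rangle$.

Let $\mathcal A$ be the pro-2 group of automorphisms $\beta$ of $\Gamma$ with
$$\beta(z)=z,\qquad\beta(x_a)=w_ax_aw_a^{-1}\quad\text{for some }w_a\in\Gamma.$$
It contains Artin's braids $A_{ab}=A_{ba}$. For $a<b$, this braid conjugates $x_a$ and $x_b$ by $x_ax_b$, conjugates $x_c$ by $[x_a,x_b]$ for $a<c<b$, and fixes the other generators. Here $[x,y]=xyx^{-1}y^{-1}$.

Regard $T$ as a subset of $\{1,\dots,n\}$. Fix a permutation $\sigma$ that fixes $T$ pointwise. Let $\mathcal C$ be the set of automorphisms taking $z$ to $z^q$ and each $x_a$ to a conjugate of $x_{\sigma a}^q$. If nonempty, it is a coset of $\mathcal A$.

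For $i\in T$, let $\partial_i$ be the map setting $x_i=1$. We also write $\partial_i$ for the induced map on $\mathcal A$ or $\mathcal C$. On $\mathcal A$ it has a section $\iota_i$: let a given automorphism act on the $x_a$ with $a\neq i$, and fix the conjugate $z(\prod_{a\ne i}x_a)^{-1}$ of $x_i$. We have $\partial_{i'}\iota_i=\iota_i\partial_{i'}$ for $i'\ne i$.

Fix $o\in T$, and let $\Gamma'=\partial_o\Gamma$. If $\psi\in\mathcal A\cup\mathcal C$ takes $x_o$ to $wx_ow^{-1}$ or $wx_o^qw^{-1}$, its *longitude* is $\ell(\psi)=\partial_ow\in\Gamma'$. For $\beta\in\mathcal A$,
$$\ell(\psi\beta)=(\partial_o\psi)(\ell(\beta))\cdot\ell(\psi).\tag{1}$$
Let $p:\Gamma'\to\mathcal A\cap\ker\partial_o$ be the continuous anti-homomorphism with $p(x_b)=A_{ob}$. Then $\ell\circ p=\mathrm{id}$. Both $\ell$ and $p$ commute with $\partial_i$ for $i\ne o$.

For a free pro-2 group, a superscript $\circ$ denotes the $(k+4)$-th term of the series $\Gamma_{(1)}=\Gamma$, $\Gamma_{(m+1)}=\Gamma_{(m)}^2[\Gamma_{(m)},\Gamma]$. In rank $r$ the $m$-th graded piece has dimension at most $(r+1)^m$. So in rank at most $2n$,
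$$\log_2|\Gamma/\Gamma^\circ|\le(2n+1)^{k+4}\le d^{1/10}.\tag{2}$$

### 3.2. An invariant form

Let $\mathcal R=\mathbb Z_2[[\varepsilon_1,\dots,\varepsilon_n]]$ and $\tau_a=1+\varepsilon_a$, with the involution $\bar\tau_a=\tau_a^{-1}$. Let $\delta_a$ be the standard basis of $\mathcal R^n$, and $\mathbf 1=\sum\delta_a$. For $u,u'\in\mathcal R^n$, define $\pi_{u,u'}:\Gamma\to GL_3(\mathcal R)$ by
$$\pi_{u,u'}(x_a)=1+\varepsilon_a\,(u_a,1,0)^{\mathsf T}(0,1,u'_a).$$
Conjugating this matrix by $\pi_{u,u'}(x_b)$ replaces $u_a$ by $u_b+\tau_b^{-1}(u_a-u_b)$, and $u'_a$ by $u'_b+\tau_b(u'_a-u'_b)$. So each $\beta\in\mathcal A$ has a matrix $G_\beta\in GL_n(\mathcal R)$, fixing $\mathbf1$, with $\pi_{u,u'}\circ\beta=\pi_{G_\beta u,\bar G_\beta u'}$.

The upper right entry of $\pi_{u,u'}(z)$ is
$$\omega(u,u')=\sum_a\varepsilon_au_au'_a+\sum_{a<b}\varepsilon_a\tau_{a+1}\cdots\tau_{b-1}\varepsilon_b\,u_au'_b.$$
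Since $\beta$ fixes $z$,
$$\omega(G_\beta u,\bar G_\beta u')=\omega(u,u').\tag{3}$$

Now specialize to $\tau_a=-1$, and put $V=\mathbb Z_2^n$. The matrices $\pi_{u,u'}(x_a)$ become involutions. The substitution above becomes an affine action $r_u$ of $\Gamma$ on $\mathbb Z_2$, in which $x_a$ is the reflection about $u_a$. The rule
$$\pi_{u,u'}\circ\psi^{-1}=\pi_{\rho(\psi)u,\rho(\psi)u'}$$
defines a representation $\rho$ on $V$ of the group generated by $\mathcal A$ and $\mathcal C$. Put
$$\lambda(u)=\sum_a(-1)^au_a,\qquad\langle u,u'\rangle=\sum_{a<b}(-1)^{a+b}(u_au'_b-u_bu'_a).$$
The entries of $\pi_{u,u'}(z)$ above the diagonal are now $\pm2\lambda(u)$, $\pm2\lambda(u')$ and
$$\omega(u,u')=-2\big(\lambda(u)\lambda(u')+\langle u,u'\rangle\big).$$
Thus $\rho(\mathcal A)$ lies in the group $\mathcal G\subset GL(V)$ fixing $\mathbf1$, $\lambda$ and $\langle\,,\rangle$. Elements of $\rho(\mathcal C)$ fix $\mathbf 1$, preserve $\ker\lambda$, and scale the form on $\ker\lambda$ by $q^{-1}$.

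Let $\Lambda$ be the lattice of linear forms on $V$ vanishing on $\mathbf1$. Since $\langle\delta_a+\delta_{a+1},u\rangle=u_a-u_{a+1}$, there is an isomorphism $f\mapsto\hat f$ from $\Lambda$ to $\ker\lambda$ with $\langle\hat f,\cdot\rangle=f$. Consequently
$$W=\big(\ker\lambda/(\ker\lambda\cap\mathbb Z_2\mathbf1)\big)\otimes\mathbb Q_2$$
is symplectic, of dimension $n-1$ or $n-2$.

### 3.3. Coordinates

Let $\mathcal S=\operatorname{Sym}^2\Lambda$, the lattice of integral quadratic forms on $V$ invariant under translation by $\mathbf1$. For $Q\in\mathcal S$, define $E_Q\in\operatorname{End}V$ linearly by $E_{fh}u=f(u)\hat h+h(u)\hat f$. Artin's formulas give
$$\rho(A_{ab})=1-E_{(u_a-u_b)^2}.$$

For $Q\in 8\mathcal S$ put $\mathsf c(Q)=(1+E_Q/2)(1-E_Q/2)^{-1}\in\mathcal G$. For $g\in\mathcal G$ put $Q_g(u)=\frac12\langle gu,u\rangle$. The following hold for $m,m'\ge4$.

- If $g\in\mathcal G$ and $g\equiv1\pmod{2^m}$, then $g=\mathsf c(Q)$ with $Q\in2^{m-1}\mathcal S$ and $Q\equiv Q_g\pmod{2^{2m-2}\mathcal S}$. Indeed, $E_Q=2(g-1)(g+1)^{-1}$.
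- If $Q\in2^m\mathcal S$ and $Q'\in2^{m'}\mathcal S$, then $\mathsf c(Q)^{-1}\mathsf c(Q+Q')=\mathsf c(Q'')$ with $Q''\equiv Q'\pmod{2^{m+m'-2}\mathcal S}$. Indeed, with $A=E_Q/2$ and $A'=E_{Q'}/2$,
$$E_{Q''}/2=(1+A)^{-1}A'\big(1-A(A+A')\big)^{-1}(1+A).$$

Let $\mathcal L$ consist of the elements of $\mathcal S$ in the $\mathbb Z_2$-span of
$$u_su_t\ \ (s\ne t\text{ in }T),\qquad 2u_tu_a\ \ (t\in T,\ a\text{ arbitrary}),\qquad4u_au_b\ \ (a,b\text{ arbitrary}).$$
Define $\mathcal L_o$ in the same way, but allowing $u_o^2$ as well. Then $4\mathcal S\subset\mathcal L\subset\mathcal L_o\subset\mathcal S$. The quotient $\mathcal L_o/\mathcal L$ has order 2. It is generated by $(u_o-u_s)(u_o-u_t)$, for any distinct $s,t\in T\setminus\{o\}$.

By the two facts above, for $j\ge9$ the sets
$$H_j=\mathsf c(2^j\mathcal L),\qquad H_{j,o}=\mathsf c(2^j\mathcal L_o)$$
are groups. Inside $2^9\mathcal S$, the map $\mathsf c$ takes cosets of these lattices to left cosets of these groups. For $j\ge10$ it induces an isomorphism $2^{j-1}\mathcal L/2^j\mathcal L_o\cong H_{j-1}/H_{j,o}$.

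## 4. Brunnian elements

Let $10\le j\le k$, and let $o\in I\subset T$ with $|I|=j$. Call $\beta\in\mathcal A$ *$I$-Brunnian* if $\partial_i\beta=1$ for all $i\in I$.

**Lemma 4.1.** If $\beta$ is $I$-Brunnian and $\ell(\beta)=1$, then $\rho(\beta)\in H_{j,o}$.

*Proof. Step 1: Magnus expansions.* Normalize each $w_a$ to have $x_a$-exponent 0 in $\Gamma^{\rm ab}$. For $i\in I\setminus\{a\}$, the element $\partial_iw_a$ commutes with $x_a$, so it is trivial. Hence every monomial of $w_a-1$ contains $\mathsf x_i$. Since $\ell(\beta)=1$, every monomial of $w_o-1$ also contains $\mathsf x_o$.

We claim that for $a\ne o$, every monomial of $w_a-1$ contains $\mathsf x_o$ at least twice. Modulo such monomials, $\beta(x_o)\equiv x_o$ and
$$\beta(x_a)\equiv x_a+(w_a-1)\mathsf x_a-\mathsf x_a(w_a-1).$$
If the claim fails, take the least degree in which it fails. Let $l_a$ be the part of $w_a-1$ of that degree that is linear in $\mathsf x_o$. The equation $\beta(z)=z$ gives $\sum_{a\ne o}\mathsf x_al_a=\sum_{a\ne o}l_a\mathsf x_a$. This nonzero sum is therefore invariant under cyclic rotation. But each of its monomials contains $\mathsf x_o$ and none begins with it, a contradiction.

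So the commutative image ($\mathsf x_a\mapsto\varepsilon_a$) of every monomial of $\mathsf x_b(w_b-1)$ is divisible by $\mathbf m=\varepsilon_o\prod_{i\in I}\varepsilon_i$, which has degree $j+1$.

*Step 2: matrix entries.* Fix $a$, and put $v=(G_\beta-1)\delta_a$. Since $w_b$ has no linear terms, its image under $\pi_{u,u'}$ is unipotent. Its $(1,2)$ entry for $u=\delta_a$ is then $v_b$. So $v_b$ is the commutative image of the part of $w_b-1$ beginning with $\mathsf x_a$. The formula for $\omega$ now shows that, for every $c$,
$$\omega(v,\delta_c)\ \text{ is divisible by }\ \mathbf n_{ac}=\operatorname{lcm}(\varepsilon_a\varepsilon_c,\mathbf m).$$

*Step 3: the diagonal.* Write $h=\omega(v,\delta_a)=\mathbf n_{aa}h_1$. We have $\omega(\mathbf1,u')=\sum_b\tau_1\cdots\tau_{b-1}\varepsilon_bu'_b$. Comparing coefficients of each $\bar v_b$, and then using (3), gives
$$\bar h+\omega(\delta_a,\bar v)=\frac{\varepsilon_a}{\tau_1\cdots\tau_a}\,\omega(\mathbf1,\bar v)=0.$$
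So (3) with $u=u'=\delta_a$ gives $\bar h-h=\omega(v,\bar v)$. The right side has no terms of degree at most $2j$.

Choose $i\in I\setminus\{o,a\}$, so that $\varepsilon_i$ divides $\mathbf n_{aa}$ exactly once. Since $\bar\varepsilon_b=-\varepsilon_b+\varepsilon_b^2-\cdots$, the coefficient of $\mathbf n_{aa}\varepsilon_i$ in $\bar h-h$ is congruent to $h_1(0)$ modulo 2. This monomial has degree at most $j+4\le 2j$. Hence $h_1(0)$ is even.

*Step 4: specialization.* Set every $\varepsilon_b=-2$. Then $G_\beta$ becomes $g=\rho(\beta)^{-1}\equiv1\pmod{2^j}$. The matrix
$$B_{ac}=\langle(g-1)\delta_a,\delta_c\rangle=-\tfrac12\omega(v,\delta_c)$$
is symmetric modulo $2^{2j}$, and $Q_g=\frac12\sum B_{ac}u_au_c$. By Steps 2 and 3, the coefficient of $u_au_c$ in $Q_g$ is divisible by $2^{\deg\mathbf n_{ac}-1}$, including when $a=c$. Thus $Q_g\in2^j\mathcal L_o$, and so $g\in H_{j,o}$. ∎

For $\psi\in\mathcal C$, let $\mathcal D_I(\psi)$ be the following finite data:

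- for each $i\in I$, the automorphism of $\partial_i\Gamma/(\partial_i\Gamma)^\circ$ induced by $\partial_i\psi$;
- the class of $\ell(\psi)$ in $\Gamma'/\Gamma'^\circ$.

**Lemma 4.2.** The data $\mathcal D_I(\psi)$ determine the coset $\rho(\psi)H_{j,o}$.

*Proof.* Suppose $\mathcal D_I(\psi\beta)=\mathcal D_I(\psi)$. Then each $\partial_i\beta$ is trivial on the finite quotient, and $\ell(\beta)\in\Gamma'^\circ$ by (1).

For each $i\in I$ in turn, replace $\beta$ by $\beta\kappa^{-1}$, where $\kappa=\iota_i\partial_i\beta$. The element $\kappa$ acts trivially on $\Gamma/\Gamma^\circ$. Its longitude lies in $\Gamma'^\circ$: it is $\partial_i\ell(\beta)$ if $i\neq o$, and it is $\kappa(w)^{-1}w$ with $w=x_1\cdots x_{o-1}$ if $i=o$. So the replacement preserves our hypotheses. It makes $\partial_i\beta=1$ and preserves any earlier equality $\partial_{i'}\beta=1$.

Finally replace $\beta$ by $\beta\,p(\ell(\beta))^{-1}$. The result satisfies the hypotheses of Lemma 4.1.

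Every factor removed has $\rho\equiv1\pmod{2^{k+3}}$. For $\kappa$ this holds because $r_u(\Gamma^\circ)$ consists of translations by multiples of $2^{k+4}$. For $p(\Gamma'^\circ)$ it holds because $\rho(A_{ob})\equiv1\pmod2$. These factors therefore map into $\mathsf c(2^{k+2}\mathcal S)\subset H_{j,o}$. ∎

**Lemma 4.3.** The group $H_{j-1}/H_{j,o}$ is generated by elements $\rho(\gamma)\in H_{j-1}$, where each $\gamma$ is $I$-Brunnian for some $I$ as above.

*Proof.* Use the basis $y_b=u_b-u_o$ $(b\ne o)$ of $\Lambda$. Let $D_b$ be differentiation along $\hat y_b$. Since $\hat y_b\equiv\delta_o+\delta_b\pmod2$, the number $D_by_c$ is odd for $c\ne b$. It is zero for $c=b$.

Put $h_b=\rho(A_{ob})$, so that $h_bu=u-2y_b(u)\hat y_b$. Given indices $b_1,b_2,\dots$, define
$$g_1=h_{b_1},\quad g_{m+1}=[g_m,h_{b_{m+1}}],\qquad Q_2=y_{b_1}y_{b_2},\quad Q_{m+1}=y_{b_{m+1}}D_{b_{m+1}}Q_m.$$
The additive commutator of $E_Q$ with $u\mapsto y_b(u)\hat y_b$ is $E_{y_bD_bQ}$. By induction, $g_m\equiv1+2^mE_{Q_m}\pmod{2^{m+1}}$ for $m\ge2$.

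We need the finer congruence
$$Q_{g_m}\equiv2^mQ_m\pmod{2^{m+1}\mathcal S}\qquad(m\ge4).\tag{4}$$
Let $m\ge3$, and write $g_m=1+2^mE_{Q_m}+2^{m+1}N$. Then $Q_{g_m}=2^m(Q_m+\langle Nu,u\rangle)$. Since $g_m\in\mathcal G$, the form $\langle N\cdot,\cdot\rangle$ is symmetric modulo 2. So all derivatives of $\langle Nu,u\rangle$ are even. With $b=b_{m+1}$ we obtain, modulo $2^{m+2}\mathcal S$,
$$Q_{g_{m+1}}\equiv Q_{g_m}-Q_{g_m}\circ h_b^{-1}=-2y_bD_bQ_{g_m}-4y_b^2Q_{g_m}(\hat y_b)\equiv2^{m+1}Q_{m+1}.$$
The first congruence holds even modulo $2^{2m-1}\mathcal S$. This proves (4).

The form $Q_{g_m}$ involves only $y_{b_1},\dots,y_{b_m}$, because $g_m-1$ kills their common kernel and has image in the span of the $\hat y_{b_i}$. If $b_1,\dots,b_{m-1}$ are distinct and $m\geq5$, then modulo 2,
$$Q_m\equiv\begin{cases}y_{b_m}(y_{b_1}+y_{b_2})&\text{if $b_m$ is a new index},\\ y_{b_1}(y_{b_1}+y_{b_2}+y_{b_{m-1}})&\text{if }b_m=b_1.\end{cases}$$
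We use sequences containing exactly $j-1$ distinct elements of $T\setminus\{o\}$. The corresponding commutator of braids is then Brunnian for the set $I$ formed by these elements and $o$.

Let $s,s',t$ denote distinct elements of $T\setminus\{o\}$, and let $a,b\notin T$. The lattice $\mathcal L_o$ has basis
$$y_sy_t,\qquad 2y_t^2,\qquad 2y_ty_a,\qquad 4y_ay_b\quad(a=b\text{ allowed}).$$
The sublattice $\mathcal L$ is cut out by requiring the coefficients of the $y_sy_t$ to have even sum. Work modulo $2^j\mathcal L_o$ and the elements already obtained.

- Length $j+1$, with $b_1=a$ and $b_m=b$, gives $2^{j+1}y_ay_b$, including $a=b$.
- Length $j$, with $b_m=t$ and $b_1=a$ or $t$, gives $2^jy_ty_a$ and $2^jy_t^2$.
- Length $j-1$ gives $2^{j-1}y_t(y_s+y_{s'})$.

At each stage the error in (4) lies in the span already obtained. The forms $y_t(y_s+y_{s'})$ span all even sums of the $y_sy_t$ modulo 2. So we obtain exactly $2^{j-1}\mathcal L/2^j\mathcal L_o$. ∎

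## 5. Frobenius as a random string link

Let $\mathbb K=\bigcup_m\mathbb F_{q^{e2^m}}$. It contains $\mu_{2^\infty}$ and has no extension of even degree. A prime of degree $m$ splits over $\mathbb K$ into $\gcd(m,e)2^{v_2(m)}$ factors of odd degree, which we call *strands*. Thus $F$ has $n$ strands, and each $P_t$ is a single strand.

For a finite set $R$ of primes of $\mathbb F_q[X]$, consider the maximal pro-2 extension of $\mathbb K(X)$ unramified outside $R\cup\{\infty\}$. Let $\Gamma_R$ and $\Pi_R$ be its Galois groups over $\mathbb K(X)$ and $\mathbb F_q(X)$. Compatibly for all $R$, fix a generator $z$ of an inertia group at $\infty$. Also fix a lift $\phi$ of the $q$-power map that lies in the corresponding decomposition group and fixes $\sqrt X$. Then $\phi$ fixes $\sqrt F$ for all monic $F$.

Order the strands of $R$. A *marking* is a choice of an inertia generator $x_a\in\Gamma_R$ at each strand $a$, such that $\prod_a x_a=z$.

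**Lemma 5.1.** Markings exist. Each is a free basis of $\Gamma_R$, and they form a torsor under the corresponding group $\mathcal A$.

*Proof.* Let $U$ be the complement of $R$ in $\mathbb A^1_{\mathbb K}$. Since $U$ is affine and $\operatorname{Gal}(\overline{\mathbb K}/\mathbb K)$ has odd order, $H^2_{\text{ét}}(U,\mathbb F_2)=0$. The group $H^2(\Gamma_R,\mathbb F_2)$ injects into it, so $\Gamma_R$ is free.

By Kummer theory, $\Gamma_R^{\rm ab}$ is the direct sum of the inertia groups at the strands. Since strands have odd degree, $z$ projects to a generator of each summand. So we can choose inertia generators with $\prod x_a\equiv z$ in $\Gamma_R^{\rm ab}$, and any such choice is a free basis.

Suppose this congruence holds modulo the $m$-th term $\gamma_m$ of the lower central series. Conjugating each $x_a$ by some $v_a\in\gamma_{m-1}$ changes the product by $\prod[v_a,x_a]$ modulo $\gamma_{m+1}$. This is an arbitrary element of $\gamma_m/\gamma_{m+1}$. Successive corrections converge to a marking.

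In two markings, corresponding generators are conjugate up to an exponent. The exponent is 1, by abelianization. ∎

Let $\mathcal P_t$ be the set of all monic primes of degree $d_t$. Let $R^*$ consist of the primes dividing $F_0$ and all primes in the $\mathcal P_t$. Order its strands with those of $F_0$ first, followed by the blocks $\mathcal P_t$. Choose a Haar-random marking of $R^*$, independently of the $P_t$. Deleting strands induces a Haar-random marking of every subset, since the deletion maps on $\mathcal A$ are surjective.

In particular, this identifies $\Gamma$ with $\Gamma_R$, for $R$ the set of primes dividing $F$. Conjugation by $\phi$ becomes an automorphism $\psi$ of $\Gamma$. It takes $z$ to $z^q$, and $x_a$ to a conjugate of a power of $x_{\sigma a}$, where $\sigma$ is the Frobenius permutation of the strands. The exponent is $q$, by abelianization. So $\psi$ is a random element of one fixed coset $\mathcal C$. Put $\Theta=\rho(\psi)$.

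**Lemma 5.2.** The operator $\Theta$ is semisimple on $W$. Its eigenvalues there are the zeros of $L_F$ of type $e$, with multiplicity.

*Proof.* The extension $\mathbb K(C_F)/\mathbb K(X)$ corresponds to the character $x_a\mapsto-1$. Let $\Delta$ be its kernel. The maximal unramified abelian quotient $H$ of $\Delta$ is the module of coinvariants of $T_2J_F$ under the odd-order group $\operatorname{Gal}(\overline{\mathbb K}/\mathbb K)$. This is the summand of $T_2J_F$ with eigenvalues of type $e$, and conjugation by $\phi$ acts on it as Frobenius.

The group $r_u(\Delta)$ consists of translations, and $r_u(z)$ is the map $y\mapsto(-1)^ny-2\lambda(u)$. So for $u\in\ker\lambda$, the homomorphism $r_u|_\Delta$ kills all inertia groups. It is zero exactly when $u$ is constant. This gives an equivariant injection $W\to\operatorname{Hom}(H,\mathbb Q_2)$. The dimensions agree by §2, so it is an isomorphism. ∎

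**Lemma 5.3.** Let $R\subset R^*\setminus\mathcal P_o$ have total degree at most $2d$ and at most $2n$ strands. Condition on the marking of $R$. Let $\tilde\ell\in\Gamma_R$ be the longitude of $\phi$ at the strand $P_o$ of $R\cup\{P_o\}$. Then the law of $\tilde\ell$ in $N=\Gamma_R/\Gamma_R^\circ$ is within $O(\exp(-\sqrt d/2))$ of uniform, in total variation.

*Proof.* Since $P_o$ is a single strand, the decomposition group containing $x_o$ has an element $\varphi$ acting on $\mathbb K$ as the $q$-power map. Then $\varphi x_o\varphi^{-1}=x_o^q$, so the image of $\varphi$ in $\Pi_R$ is $\tilde\ell^{-1}\phi$. In $\Pi_R$ this decomposition group is unramified, and it maps isomorphically onto $\operatorname{Gal}(\mathbb K/\mathbb F_q)$. Therefore $(\tilde\ell^{-1}\phi)^{d_o}$ is a Frobenius element at $P_o$.

The group $\Pi_R$ has a finite quotient $N\rtimes\mathbb Z/e2^m$ for some $m$, with $\phi$ generating the cyclic factor. The corresponding cover is tame, with geometric group $N$ and genus $g'=O(d|N|)$. We apply the explicit Chebotarev theorem [FJ, Prop. 6.4.8]. For a conjugacy class $C\subset N\phi^{d_o}$, it says that the number of primes of degree $d_o$ with Frobenius in $C$ is
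$$\frac{|C|}{d_o|N|}\Big(q^{d_o}+O\big((|N|+g')\,q^{d_o/2}\big)\Big).$$
The $d_o$-th power map is a bijection of this finite group, because $d_o$ is prime to $2e$. By (2) and $q\geq3$, the conjugacy class of $\tilde\ell^{-1}\phi$ is therefore distributed like that of a uniform element of $N\phi$, up to the stated error.

Conjugacy classes in $N\phi$ are $N$-orbits. So it remains to see that the law of $\tilde\ell^{-1}\phi$ is invariant under conjugation by $N$. For $w\in\Gamma_R$, change the marking of $R\cup\{P_o\}$ by $p(w)$. This preserves Haar measure and the marking of $R$. It conjugates $x_o$ by a lift of $w$, and hence conjugates $\tilde\ell^{-1}\phi$ by $w$. ∎

## 6. Equidistribution

**Theorem 6.1.** Let $10\le j\le k$, $o\in T$ and $h\in H_{j-1}$. The laws of the cosets $\Theta H_{j,o}$ and $\Theta hH_{j,o}$ are within $\eta$ of each other in total variation.

*Proof.* Let $\gamma$ be $I$-Brunnian, with $o\in I$ and $|I|=j$. We compare the laws of $\mathcal D_I(\psi)$ and $\mathcal D_I(\psi\gamma)$.

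Put $I'=I\setminus\{o\}$ and $B=\bigcap_{i\in I'}\ker\partial_i\subset\Gamma'$. The two sets of data have the same deletions. By (1), their longitudes differ by left multiplication by $(\partial_o\psi)(\ell(\gamma))\in B$. The class of this element modulo $\Gamma'^\circ$ is determined by the deletion data. So the difference of the two probabilities of any given value has the form
$$\Sigma=\mathbb E\Big[f(\ell(\psi))\prod_{i\in I}f_i(\partial_i\psi)\Big].$$
Here each $f_i$ is an indicator function. The function $f$ is defined on $\Gamma'/\Gamma'^\circ$, satisfies $|f|\le1$, and has mean zero on every coset $Bw$.

Once the marking of $R^*$ is fixed, $\partial_i\psi$ does not depend on $P_i$. Applying Cauchy–Schwarz once for each $i\in I'$ gives
$$|\Sigma|^{2^{j-1}}\le\mathbb E\prod_{\nu\in\{0,1\}^{I'}}f(\ell(\psi_\nu))\,f_o(\partial_o\psi_\nu).$$
Each $P_i$ with $i\in I'$ has been replaced by two independent copies $P_i^0,P_i^1$, and $\psi_\nu$ is formed using the $P_i^{\nu_i}$. The event that some $P_i^0=P_i^1$ has probability $O(\exp(-\sqrt d/2))$, and we discard it.

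Condition on the set $R$ of all the primes involved other than $P_o$, and on its marking. The factors $f_o(\partial_o\psi_\nu)$ are now constant. Moreover $\ell(\psi_\nu)=\mathrm{pr}_\nu(\tilde\ell)$, where $\mathrm{pr}_\nu:\Gamma_R\to\Gamma'$ deletes the unused copies. By Lemma 5.3 we may treat $\tilde\ell$ as Haar-random, with error $O(\exp(-\sqrt d/2))$.

Embed $\Gamma'$ in $\Gamma_R$ using the copies $P_i^0$. For $b\in B$ we have $\mathrm{pr}_0(b)=b$, and $\mathrm{pr}_\nu(b)=1$ for $\nu\ne0$. Replace $\tilde\ell$ by $b\tilde\ell$ and average over $b\in B$. Only the factor with $\nu=0$ changes, and its average is zero. Hence
$$|\Sigma|^{2^{j-1}}\ll\exp(-\sqrt d/2),\qquad\text{so}\qquad|\Sigma|\le\exp(-d^{2/5}).$$

By (2), the data take at most $|\Gamma/\Gamma^\circ|^{nk+1}\le\exp(d^{1/5})$ values. So the two laws are within $\exp(-d^{1/3})$. By Lemma 4.2, the same is true of the laws of $\Theta H_{j,o}$ and $\Theta\rho(\gamma)H_{j,o}$.

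The group $H_{j-1}/H_{j,o}$ acts on left cosets of $H_{j,o}$ by right multiplication. It is elementary abelian of rank at most $n^2$. By Lemma 4.3, each of its elements is a product of at most $n^2$ such elements $\rho(\gamma)$. The triangle inequality completes the proof. ∎

## 7. Proof of Proposition 2.2

Fix representatives $\Theta_0\in\rho(\mathcal C)$ of the finitely many left cosets of $H_9$ that meet $\rho(\mathcal C)$. Write
$$\Theta=\Theta_0\,\mathsf c(Q),\qquad Q\in2^9\mathcal L.$$

Let $f$ be a nonzero polynomial on $\mathcal S\otimes\overline{\mathbb Q}_2$, and let $B=Q_0+2^j\mathcal L$ be a ball. Write $f(Q_0+2^jx)$ in coordinates $x$ on $\mathcal L$, and scale it so that its largest coefficient is a unit. Let $f_B$ be its reduction, a nonzero polynomial over $\overline{\mathbb F}_2$. It is well defined up to translation and scaling.

Call $f$ *admissible* if, for every ball $B$, there is some $o=o(B)\in T$ such that $f_B$ is invariant under translation by $2\mathcal L_o/2\mathcal L$.

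**Lemma 7.1.** Suppose that for each $\Theta_0$ we are given an admissible $f$ of degree at most $D$. Then $\Pr(f(Q)=0)\ll D2^{-k}$.

*Proof.* Let $B_j=Q+2^j\mathcal L$ and $m_j=\deg f_{B_j}$. If $f(Q)=0$, then $m_k\ge1$.

Let $\mu_j$ be the order of vanishing of $f_{B_{j-1}}$ at the point of $\mathcal L/2\mathcal L$ corresponding to $B_j$. Then $m_j\le\mu_j$. Indeed, the normalized expansion about $Q$ has a unit coefficient in degree $\mu_j$. After the substitution $x\mapsto2x$, that term is larger than every term of higher degree.

We use the multiplicity Schwartz–Zippel lemma [DKSS]: the average order of vanishing of a nonzero polynomial over $\{0,1\}^N$ is at most half its degree. On the event $o(B_{j-1})=o$, the number $\mu_j\in[0,D]$ depends only on $\Theta H_{j,o}$. Apply Theorem 6.1, average over $h\in H_{j-1}$, and sum over $o$. This gives
$$\mathbb E\,m_j\le\tfrac12\,\mathbb E\,m_{j-1}+kD\eta\qquad(10\le j\le k).$$
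Hence $\mathbb E\,m_k\le D(2^{9-k}+2k\eta)\ll D2^{-k}$. ∎

From now on all operators act on $W\otimes\overline{\mathbb Q}_2$. The map $Q\mapsto E_Q$ is a linear surjection onto $\mathfrak{sp}(W)$. Let $\mathcal U$ be the open set of $Q$ for which $1\pm E_Q/2$ are invertible. It contains $2^9\mathcal L$. The Cayley transform identifies its image in $\mathfrak{sp}(W)$ with a dense open subset of $Sp(W)$. Also, $\Theta_0$ is a scalar multiple of an element of $Sp(W)$.

### Part (a): multiple zeros

By Lemma 5.2, a multiple zero of type $e$ makes $\Theta$ non-cyclic: its minimal polynomial has degree less than $r=\dim W$. Regular elements of $Sp(W)$ are cyclic. By Steinberg's theorem [St, Thm. 1.3], the irregular elements of a semisimple group form a closed set of codimension 3. Hence
$$Z=\{Q\in\mathcal U:\Theta_0\mathsf c(Q)\text{ is non-cyclic}\}$$
has codimension at least 2.

Put $A=\Theta_0(1+E_Q/2)\operatorname{adj}(1-E_Q/2)$. The set $Z$ is cut out in $\mathcal U$ by the minors expressing linear dependence of $1,A,\dots,A^{r-1}$. These have degree at most $n^3$. Their greatest common divisor has no zero in $\mathcal U$, by the codimension bound. Dividing it out and taking two general linear combinations gives coprime polynomials $f_1,f_2$ of degree at most $n^3$ that vanish on $Z$.

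Fix $o\in T$ and $Y\in\mathcal L_o\setminus\mathcal L$. If some $f_i$ is constant in the direction $Y$, let $f=f_i$. Otherwise let $f$ be the resultant of $f_1$ and $f_2$ in that direction. Then $f$ is nonzero, has degree at most $n^6\le M^{12}$, vanishes on $Z$, and is constant in the direction $Y$. It is therefore admissible, and Lemma 7.1 proves (a).

### Part (b): a prescribed zero

Take
$$f(Q)=\det\big(\Theta_0-\xi+\tfrac12(\Theta_0+\xi)E_Q\big).$$
On $\mathcal U$ this equals $\det(\Theta_0\mathsf c(Q)-\xi)\det(1-E_Q/2)$. It has degree at most $n$. It is nonzero, since a general element of $\Theta_0Sp(W)$ does not have eigenvalue $\xi$. By Lemmas 5.2 and 7.1, it suffices to prove that $f$ is admissible.

Fix a ball $B=Q_0+2^j\mathcal L$. Give $K=\overline{\mathbb Q}_2(x)$ the Gauss norm, with valuation ring $O$ and maximal ideal $\mathfrak p$. Let $Q=Q_0+2^jx$ be the generic point of the ball. There is an endomorphism $\mathsf R$ of $W\otimes K$ such that
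$$\frac{f(Q+2^jsY)}{f(Q)}=\det(1+s\mathsf RE_Y).\tag{5}$$
For $Y\in\mathcal L\otimes O$, the left side lies in $O[s]$, by the definition of the Gauss norm.

On $\Lambda\otimes O$ define $R(v,w)=v(\mathsf R\hat w)$ and $S(v,w)=R(v,w)+R(w,v)$. Let $\Delta$ denote Gram determinants of $R$. For $Y=vw$, expression (5) equals
$$1+sS(v,w)-s^2\Delta(v,w).$$
For $Y=vw+v'w'$, its $s^4$ coefficient is $\Delta(v,v',w,w')$.

For $J\subset T$, let $\Lambda_J$ be the $O$-span of the $u_a-u_b$ with $a,b\in J$. The definition of $\mathcal L$ gives:

- (i) $2S(v,v')$ and $4\Delta(v,v')$ lie in $O$ for all $v,v'\in\Lambda_T$.
- (ii) If $J,J'$ are disjoint, $v,v'\in\Lambda_J$ and $w,w'\in\Lambda_{J'}$, then $S(v,w)$, $\Delta(v,w)$ and $\Delta(v,v',w,w')$ lie in $O$.

It suffices to find distinct $o,a,b\in T$ such that $v=u_o-u_a$ and $v'=u_o-u_b$ satisfy
$$2S(v,v')\in\mathfrak p,\qquad4\Delta(v,v')\in\mathfrak p.\tag{6}$$
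For then (5) reduces to 1 for $Y=2vv'$, and this element generates $2\mathcal L_o/2\mathcal L$.

*Step 1: $S$ is integral on $\Lambda_J$ for some $J$ of size 6.* Take disjoint sets $J_1,J_2,J_3\subset T$ of size 6. Choose $w\in\bigcup_i\Lambda_{J_i}$ maximizing $|R(w,w)|$, say $w\in\Lambda_{J_3}$. Put $\kappa=R(w,w)$. If $|\kappa|\le1$, polarization proves the claim.

Otherwise put $l(v)=R(v,w)$. By (ii),
$$\Delta(v,w)=\kappa R(v,v)+l(v)^2-l(v)S(v,w)\in O\qquad(v\in\Lambda_{J_1}+\Lambda_{J_2}).$$
By maximality of $|\kappa|$, this gives $|l|\le|\kappa|$ on $\Lambda_{J_1}$ and on $\Lambda_{J_2}$, hence on their sum. Dividing by $\kappa$ shows that $R(v,v)+l(v)^2/\kappa\in O$ on that sum. Polarizing,
$$S(v,v')+2l(v)l(v')/\kappa\in O.$$
By (ii), $2l(v)l(v')/\kappa\in O$ for $v\in\Lambda_{J_1}$ and $v'\in\Lambda_{J_2}$. The same then holds when $v,v'$ both lie in whichever of these two lattices gives $l$ the smaller norm. On that lattice $S$ is integral.

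*Step 2: the determinant.* On $\Lambda_J$ we have
$$4\Delta(v,v')=S(v,v)S(v',v')-S(v,v')^2+\big(R(v,v')-R(v',v)\big)^2.$$
So (i) and Step 1 show that $2R$ is integral. Its reduction is symmetric. Over the algebraic closure of the residue field, which has characteristic 2, write this reduction as $\theta\otimes\theta+\Omega$, with $\theta$ linear and $\Omega$ alternating. Its Gram determinants of even size equal those of $\Omega$, since the adjugate of an alternating matrix of even size is alternating.

Split $J$ into two triples. Form $v,v'$ from the first as in (6), and $w,w'$ from the second. By (ii), $\Omega$ pairs each of $v,v'$ trivially with each of $w,w'$. Also by (ii), its Gram determinant on all four vectors is zero. Hence $\Omega(v,v')\,\Omega(w,w')=0$, so $4\Delta\in\mathfrak p$ for one of the two triples. That triple satisfies (6), because $S$ is integral on $\Lambda_J$.

Thus $f$ is admissible. This proves Proposition 2.2, and with it Theorems A and B. ∎
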